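\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

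\begin{document}

\title[The log-Sobolev constant of the Kawasaki dynamics]{The limit of the logarithmic Sobolev constant of the Kawasaki dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under a mixing condition, the logarithmic Sobolev constant of the Kawasaki dynamics in a box of side $N$ is known to be of order $N^{-2}$. This article determines its exact asymptotics on the torus. After diffusive rescaling, the logarithmic Sobolev constant and the optimal rate of entropy decay both converge to the optimal rate of decay of the free energy along the hydrodynamic equation. The result holds in every dimension, needs no gradient condition, and covers the Ising model at every temperature above the critical one. The limit can be smaller than that of the spectral gap by an arbitrarily large factor. The proof combines a two-scale decomposition of the entropy and a local Cram\'er theorem with a representation of the Green--Kubo matrix by quasi-local flows.
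\end{abstract}

\maketitle
\tableofcontents

\section*{Notation and conventions}

\begin{itemize}
\item Constants $C$ may depend on the dimension $d$, the interaction, the rates and the density $m$, but not on $N$. Further dependencies appear as subscripts. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$.
\item $\T^d=(\R/\Z)^d$, $\T_N=(\Z/N\Z)^d$ and $n=N^d$. Lattice distances are taken in the maximum norm. The side $N$ is always large compared with the other parameters.
\item For a configuration $\eta$ of zeros and ones, $\eta^x$ is obtained by flipping $\eta_x$, and $\eta^{xy}$ by exchanging $\eta_x$ and $\eta_y$. For a nearest-neighbor bond $b=\{x,y\}$ we put $\eta^b=\eta^{xy}$ and $\nabla_bF(\eta)=F(\eta^b)-F(\eta)$. We set $b_i=\{0,e_i\}$.
\item A function $g$ on $\{0,1\}^{\Z^d}$ is local if it depends on finitely many sites, and $\tau_xg(\eta)=g(\eta_{x+\cdot})$. Configurations on $\T_N$ are extended periodically.
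\item $P(g)$ is the expectation of $g$ under $P$, and $\cH(P|P')$ is the relative entropy. We write $\cH_A(P|P')$ for the relative entropy of the laws of $\eta_A=(\eta_x)_{x\in A}$.
\end{itemize}

\section{Introduction and main results}

A conservation law slows down the approach to equilibrium, because an excess of particles has to be carried across the system. For the Kawasaki dynamics of a lattice gas there are two classical ways to make this precise. The first is the hydrodynamic limit: on the time scale $N^2$ the particle density follows a nonlinear diffusion equation. For Gibbs measures with a mixing condition this was proved by Varadhan and Yau~\cite{VY97}. The second is through functional inequalities. Lu and Yau~\cite{LuY93} showed that the spectral gap is of order $N^{-2}$. Yau~\cite{Yau96} showed the same for the constant in the logarithmic Sobolev inequality (LSI), and another proof was given by Cancrini, Martinelli and Roberto~\cite{CMR02}.

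These results give the LSI constant only up to a bounded factor. They leave open whether the rescaled constant converges, and whether the hydrodynamic equation determines the limit. The hydrodynamic limit does not answer this. It concerns states whose relative entropy is proportional to the volume, while the LSI has to hold at every size of the entropy. In this article we answer both questions affirmatively. We prove:
\begin{itemize}
\item Convergence of the LSI constant and of the entropy decay rate to the corresponding constant of the hydrodynamic equation (see Theorem~\ref{t_lsi}).
\item As a step of the argument, convergence of the spectral gap to the gap of the linearized equation (see Theorem~\ref{t_gap}).
\item That the two limits can differ by an arbitrarily large factor (see Theorem~\ref{t_ratio}).
\end{itemize}

Several earlier works connect entropy estimates with macroscopic quantities. Lee and Yau~\cite{LeeY98} related the time to stationarity of the simple exclusion process to its hydrodynamic limit. For entropies proportional to the volume, the passage from microscopic to macroscopic entropy was studied in~\cite{Kos01}, and that of the Donsker--Varadhan functional in~\cite{BGL23}. Our question has analogues for diffusions with small noise, settled by Chewi and Stromme~\cite{CS24}, and for mean-field systems, see~\cite{DGPS23,MF26}. In those settings no averaging of the rates takes place. We are not aware of an earlier result on the limit of the LSI constant for a non-gradient system or for a non-product Gibbs measure.

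Section~\ref{s_setting} introduces the dynamics and its hydrodynamic equation. Section~\ref{s_results} states the results and describes the method.

\subsection{The Kawasaki dynamics and its hydrodynamic equation}\label{s_setting}

Let $d\ge1$ and let $H=\sum_A\Phi_A(\eta_A)$ be a translation invariant Hamiltonian, with $\Phi_A=0$ if the diameter of $A$ exceeds an integer $r\geq1$. For a finite set $\Lambda$, a boundary condition $\zeta$ and chemical potentials $\lambda\in\R^\Lambda$, the grand canonical measure $\nu_\Lambda^{\zeta,\lambda}$ has weights proportional to $\exp(-H+\sum_x\lambda_x\eta_x)$. Canonical measures are obtained by taking $\lambda$ constant and conditioning on the number of particles. Throughout, we assume strong spatial mixing, uniformly in the chemical potentials: for all $\Delta\subset\Lambda$, $y\notin\Lambda$, $\zeta$ and $\lambda$,
\begin{equation}\tag{SM}\label{SM}
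\big\|\nu_\Lambda^{\zeta,\lambda}|_\Delta-\nu_\Lambda^{\zeta^y,\lambda}|_\Delta\big\|_{TV}\le Ce^{-\dist(y,\Delta)/C}.
\end{equation}
This holds for every interaction if $d=1$, and at high temperature by Dobrushin's criterion. For the Ising model $H=-\beta\sum_{\{x,y\}}(2\eta_x-1)(2\eta_y-1)$, the sum running over bonds, it holds for all $d\ge2$ and $0\le\beta<\beta_c$ by a theorem of Ding, Song and Sun~\cite{DSS23}.

Under~\eqref{SM} each constant $\lambda$ has a unique infinite-volume Gibbs measure. We label it by its density $\rho\in(0,1)$ and write $\nu_\rho$ and $\lambda(\rho)$. The map $\rho\mapsto\nu_\rho$ extends weakly continuously to $[0,1]$. The compressibility $\chi(\rho)=\sum_x\Cov_{\nu_\rho}(\eta_0,\eta_x)$ is positive and continuous, $\lambda'=1/\chi$, and $|\lambda(\rho)-\log\frac{\rho}{1-\rho}|\le C$.

The exchange rates $c_b$ are strictly positive local functions with $c_{b+x}=\tau_xc_b$ that satisfy the detailed balance condition $c_b(\eta)=c_b(\eta^b)e^{-\nabla_bH(\eta)}$. Fix $m\in(0,1)$ and integers $k_N$ with $m_N:=k_N/n\to m$. Let $\Omega_N$ be the set of configurations on $\T_N$ with $k_N$ particles, and let $\mu$ be the canonical measure on $\Omega_N$. The Kawasaki dynamics in diffusive time has generator $N^2\sum_bc_b\nabla_b$ and Dirichlet form
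\[
\cE(F,G)=\frac{N^2}2\sum_b\mu\big(c_b\,\nabla_bF\,\nabla_bG\big),\qquad\cE(F)=\cE(F,F).
\]

\begin{definition}[Microscopic constants]
Let $\Ent(f)=\mu(f\log f)-\mu(f)\log\mu(f)$. The LSI constant, the entropy decay rate and the spectral gap are
\[
\alpha_N=\inf_F\frac{2\,\cE(F)}{\Ent(F^2)},\qquad
\tilde\alpha_N=\inf_{f>0}\frac{\cE(f,\log f)}{2\Ent(f)},\qquad
\gamma_N=\inf_F\frac{\cE(F)}{\Var_\mu(F)}.
\]
\end{definition}

With this normalization $\alpha_N\le\tilde\alpha_N\le\gamma_N$ (cf.~\cite{DS96}).

We turn to the macroscopic side. For $d$-tuples of functions on $\{0,1\}^{\Z^d}$ put
\[
\langle\omega,\omega'\rangle_\rho=\frac12\sum_{i=1}^d\nu_\rho\big(c_{b_i}\omega_i\omega_i'\big),\qquad\|\omega\|_\rho^2=\langle\omega,\omega\rangle_\rho .
\]
For $p\in\R^d$ and a local function $g$ let $\omega^{p,g}_i=p_i(\eta_0-\eta_{e_i})+\sum_x\nabla_{b_i}\tau_xg$. The diffusion matrix is the symmetric matrix given by the variational form of the Green--Kubo formula,
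\begin{equation}\label{e_D}
\chi(\rho)\,p\cdot D(\rho)p=\inf_g\|\omega^{p,g}\|_\rho^2 .
\end{equation}
The hydrodynamic equation is $\partial_t\rho=\Div(D(\rho)\nabla\rho)$. Along its smooth solutions one has $\frac{d}{dt}\cS=-\cI$, where
\[
\cS(\rho)=\int_{\T^d}s(\rho),\qquad
s(x)=\int_m^x\big(\lambda(y)-\lambda(m)\big)\,dy,\qquad
\cI(\rho)=\int_{\T^d}\frac{\nabla\rho\cdot D(\rho)\nabla\rho}{\chi(\rho)} .
\]
The function $s$ is convex and continuous on $[0,1]$. We extend it continuously by constants to $\R$, and note that $s(x)\lesssim(x-m)^2$.

\begin{definition}[Macroscopic constants]
We set
\[
\alpha_*=\inf_\rho\frac{\cI(\rho)}{2\,\cS(\rho)},\qquad
\gamma_*=4\pi^2\min_{k\in\Z^d\setminus\{0\}}k\cdot D(m)k,
\]
where the infimum runs over smooth non-constant $\rho:\T^d\to(0,1)$ with mean $m$.
\end{definition}

We will see in Lemma~\ref{l_dual} that $D$ is continuous on $(0,1)$ and that $D/\chi\ge1/C$. Testing with small perturbations of $m$ gives $\alpha_*\le\gamma_*$. The Poincar\'e inequality on $\T^d$ gives $\alpha_*>0$.

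\subsection{Main results}\label{s_results}

\begin{theorem}[Limit of the LSI constant]\label{t_lsi}
Assume~\eqref{SM}. For all rates as above and every $m\in(0,1)$,
\[
\lim_{N\to\infty}\alpha_N=\lim_{N\to\infty}\tilde\alpha_N=\alpha_*.
\]
\end{theorem}

Theorem~\ref{t_lsi} sharpens the bounds of~\cite{Yau96,CMR02}, which we use as an input. It says that the law $P_t$ of the dynamics satisfies $\cH(P_t|\mu)\le e^{-2(\alpha_*-o(1))t}\cH(P_0|\mu)$ for all initial laws and all times, and that $\alpha_*$ cannot be improved. By Gross's theorem~\cite{Gro75} it also gives the asymptotically optimal rate of hypercontractivity.

\begin{theorem}[Limit of the spectral gap]\label{t_gap}
Under the same assumptions, $\gamma_N\to\gamma_*$.
\end{theorem}

We deduce both theorems in Section~\ref{s_main}. The last result shows that the nonlinear variational problem for $\alpha_*$ cannot be replaced by its linearization. It is proved in Section~\ref{s_ratio}.

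\begin{theorem}[The two limits differ]\label{t_ratio}
Let $H=0$, $d\ge1$ and $m\in(0,1)$. For every $\eps>0$ there are rates with $\alpha_*\le\eps\gamma_*$.
\end{theorem}

Let us describe the proof of Theorem~\ref{t_lsi}. We follow the two-scale approach of Grunewald, Otto, Villani and Westdickenberg~\cite{GOVW09} and condition on the particle numbers in $M^d$ blocks. The conditional entropy is at most $CM^{-2}\cE$, so the unknown constant of~\cite{Yau96} disappears as $M\to\infty$. A local Cram\'er theorem compares the remaining entropy with $\cS$. Block observables are too rough to give the right constant in the Dirichlet form, and there we work with Fourier modes. The technique of conditioning on blockwise observables, for which the measure factorizes, and transferring the result to smooth ones is used by Dizdar, Menz, Otto and Wu~\cite{DMOW18}. In our setting all errors must be small compared with the entropy, even when the entropy is far below the volume. This is why we bound the Dirichlet form through an identity for flows, and not through the usual non-gradient replacement.

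\section{Proof of Theorem~\ref{t_lsi} and Theorem~\ref{t_gap}}\label{s_main}

The theorems follow from three statements, whose proofs we postpone to Section~\ref{s_props}.

\begin{proposition}[Upper bounds]\label{p_upper}
We have $\limsup\tilde\alpha_N\le\alpha_*$ and $\limsup\gamma_N\le\gamma_*$.
\end{proposition}

\begin{proposition}[Sharp LSI with a defect]\label{p_defect}
For every $0<\alpha<\alpha_*$ and all $F$,
\[
\alpha\Ent(F^2)\le2\,\cE(F)+C_\alpha\,\mu(F^2).
\]
\end{proposition}

\begin{proposition}[Bounded functions]\label{p_bounded}
Suppose that along a subsequence the functions $g_N:\Omega_N\to\R$ are uniformly bounded and converge in law under $\mu$. Then
\[
\gamma_*\lim\Var_\mu(g_N)\le\liminf\cE(g_N),\qquad
\gamma_*\lim\Ent(g_N^2)\le2\liminf\cE(g_N).
\]
\end{proposition}

Given a function $g$ and a level $T\ge2$, write $g'=\max(-T,\min(g,T))$ and $g''=g-g'$. Both are non-decreasing functions of $g$, so
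\begin{equation}\label{e_split}
\cE(g')+\cE(g'')\le\cE(g).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t_gap}]
Let $g_N$ have mean zero, variance one and $\cE(g_N)=\gamma_N$. By Propositions~\ref{p_upper} and~\ref{p_defect}, $\Ent(g_N^2)$ is bounded. Hence $g_N^2$ is uniformly integrable, and $\Var_\mu(g_N')\to1$ as $T\to\infty$, uniformly in $N$. Proposition~\ref{p_bounded} for $g_N'$ and~\eqref{e_split} give $\liminf\gamma_N\ge\gamma_*$. The opposite bound is in Proposition~\ref{p_upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_lsi}]
By Proposition~\ref{p_upper} it suffices to show $\limsup\Ent(F_N^2)\le2/\alpha_*$ whenever $F_N\ge0$ and $\cE(F_N)=1$. We remove the defect by a splitting of the type introduced by Brezis and Lieb~\cite{BL83}.

Put $a_N=\mu(F_N)$ and $g_N=F_N-a_N$. By Theorem~\ref{t_gap} and Proposition~\ref{p_defect}, $\mu(g_N^2\log_+g_N^2)$ is bounded. Passing to a subsequence, we may assume that $a_N\to a\in[0,\infty]$ and that $g_N$ converges in law to some $g$. Fatou's lemma gives $\E[g^2\log_+g^2]<\infty$. Together with uniform integrability this yields
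\begin{equation}\label{e_tail}
\lim_{T\to\infty}\limsup_{N\to\infty}\Big(\mu\big((g_N'')^2\big)+T^2\log T\;\mu(|g_N|>T)\Big)=0 .
\end{equation}
If $a=0$, then $\mu(F_N^2)\to0$ by uniform integrability, and the claim follows from Proposition~\ref{p_defect}.

Let $a>0$. Define $\theta\geq0$ by $\theta^2=\mu((a_N+g_N')^2)$. For large $T$ and $N$ we have $\theta\ge\frac12\min(a,1)$ and $|\theta-a_N|\le C$. Let $\Psi(x)=x^2\log(x^2/\theta^2)-x^2+\theta^2\ge0$. For every $G$ we have $\Ent(G^2)\le\mu(\Psi(G))$, with equality for $G=a_N+g_N'$. Thus
\begin{equation}\label{e_BL}
\Ent(F_N^2)\le\Ent\big((a_N+g_N')^2\big)+\mu\big(\Psi(F_N)\one_{|g_N|>T}\big).
\end{equation}
By Proposition~\ref{p_bounded}, the limit of the first term on the right is at most $\frac2{\gamma_*}\liminf\cE(g_N')$. If $a=\infty$ we use here that this term equals $2\Var_\mu(g_N')+o(1)$.

For the second term, scaling gives $\Psi(\theta+x)\le x^2\log_+(x^2/\theta^2)+Cx^2$ for $x\ge-\theta$. Since $|F_N-\theta-g_N''|\le2T$, it follows that
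\[
\Psi(F_N)\le(1+\eps)(g_N'')^2\log_+(g_N'')^2+C_{\eps,a}T^2\log T .
\]
For large $T$ we have $\mu((g_N'')^2)\le1$, and then
\[
\mu\big((g_N'')^2\log_+(g_N'')^2\big)\le\Ent\big((g_N'')^2\big)+\mu(|g_N|>T).
\]
We apply Proposition~\ref{p_defect} to $g_N''$. Up to an error which vanishes as $T\to\infty$ by~\eqref{e_tail}, we obtain from~\eqref{e_BL} that
\[
\limsup\Ent(F_N^2)\le\frac2{\gamma_*}\liminf\cE(g_N')+\frac{2(1+\eps)}\alpha\limsup\cE(g_N'').
\]
By $\alpha<\gamma_*$ and~\eqref{e_split}, the right side is at most $2(1+\eps)/\alpha$. Now let $T\to\infty$, then $\eps\to0$ and $\alpha\to\alpha_*$.
\end{proof}

\subsection{Basic principles}\label{s_basic}

We collect the known results and the equilibrium estimates on which the three propositions rest. Let $\nu$ be a grand canonical measure on a subset $\Lambda$ of $\Z^d$ or of $\T_N$, and let $g$ be local. Condition outside a neighborhood of the support of $g$ and flip boundary spins one at a time. Then~\eqref{SM} gives
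\begin{equation}\label{e_mix}
|\nu(g)-\nu'(g)|\le C_ge^{-\ell/C}
\end{equation}
whenever $\nu$ and $\nu'$ have the same domain, boundary values and chemical potentials within distance $\ell$ of that support. In particular
\begin{equation}\label{e_cov}
|\Cov_\nu(\eta_x,\eta_y)|\lesssim\Var_\nu(\eta_x)\,e^{-|x-y|/C}.
\end{equation}
Put $R_y(\eta)=e^{H(\eta)-H(\eta^y)}$. Flipping the boundary spin at $y$ multiplies the probability of an event $A$ by $\nu(R_y|A)/\nu(R_y)$. By~\eqref{e_mix},
\begin{equation}\label{e_ratio}
\nu(R_y|A)/\nu(R_y)=1+O(e^{-\ell/C})
\end{equation}
if $A$ depends only on sites at distance at least $\ell$ from $y$. The mixing hypotheses of~\cite{Yau96,VY97,CMR02} are covariance and ratio bounds of this kind, and they follow from~\eqref{SM} in the same way.

\begin{theorem}[\cite{LuY93,Yau96,CMR02}]\label{t_yau}
Let $P$ be a canonical measure on a cube $\Lambda$ of side $L$, with any boundary condition and any number of particles. Then
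\[
\Var_P(F)+\Ent_P(F^2)\lesssim L^2\sum_{b\subset\Lambda}P\big((\nabla_bF)^2\big).
\]
\end{theorem}

The moving particle lemma (\cite{SY95}, see also~\cite{Yau96,VY97}) states that $\mu((F(\eta^{xy})-F)^2)\lesssim|x-y|\sum_b\mu((\nabla_bF)^2)$. Here the sum runs over a shortest path from $x$ to $y$ that adjusts one coordinate after the other. Summation gives
\begin{equation}\label{e_mpl}
\sum_{x,y\in\T_N}\mu\big((F(\eta^{xy})-F)^2\big)\lesssim n\,\cE(F).
\end{equation}
The remaining input, the Varadhan--Yau theorem on closed forms, is stated as Theorem~\ref{t_VY} below. The next two lemmas are standard in substance.

\begin{lemma}[Grand canonical estimates]\label{l_gc}
Let $\Lambda$ have $v$ sites, let $Y$ be the number of particles in $\Lambda$, and put $\bar y=\nu(Y)$ and $\sigma^2=\bar y(v-\bar y)/v$.
\begin{enumerate}
\item[(i)] If $g$ is local and $X=\sum_xa_x\tau_xg$, then for every set $A$ of sites
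\[
\log\nu\big(e^{X-\nu(X)}\big)\le C_g\sum_xa_x^2,\qquad
\log\nu\big(e^{\nu(X|\eta_A)-\nu(X)}\big)\le C_g|A|\max_xa_x^2 .
\]
\item[(ii)] Let $\lambda$ be constant. Then $\Var_\nu(Y)\asymp\sigma^2\asymp ve^{-|\lambda|}$. If $W$ depends on at most two sites and $|W|\le1$, then $|\nu(We^{itY})|\lesssim e^{-\sigma^2t^2/C}$ for $|t|\le\pi$. Moreover $\max_j\nu(Y=j)\lesssim1/\sigma$, and $\nu(Y=\bar y)\asymp1/\sigma$ if $\bar y$ is an integer.
\item[(iii)] If $\max_x|\lambda_x|\le C$, then $\nu(Y=j+1)/\nu(Y=j)\asymp(v-j)/(j+1)$ for $0\le j<v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), reveal the spins one by one, starting with those in $A$. By~\eqref{e_mix}, the martingale increment at $y$ is at most $C_g\sum_x|a_x|e^{-|x-y|/C}$. Azuma's inequality gives both bounds.

For (ii), choose at least $v/C$ sites at mutual distance larger than $r$, and condition on all other spins. The chosen spins become independent, with variances $\asymp e^{-|\lambda|}\asymp\sigma^2/v$. This gives the lower bound on the variance and the bound on $\nu(We^{itY})$. Fourier inversion then bounds $\nu(Y=j)$ from above. The upper bound on the variance is~\eqref{e_cov}. By Chebyshev's inequality, the conditional mean of $Y$ is within $C\sigma$ of $\bar y$ with probability at least $1/2$. So the local limit theorem for sums of independent Bernoulli variables gives $\nu(Y=\bar y)\gtrsim1/\sigma$, provided $\sigma$ exceeds a constant. Otherwise $\bar y$ or $v-\bar y$ is bounded, say $\bar y$. Relative to the empty configuration, one with $j$ particles then has weight between $(Cv)^{-j}$ and $(C/v)^j$, whence $\nu(Y=\bar y)\gtrsim1$.

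For (iii), adding a particle changes the weight by a bounded factor.
\end{proof}

Let $\nu_N$ be the grand canonical measure on $\T_N$ with density $m_N$. Its chemical potential $\lambda_N$ tends to $\lambda(m)$. We have $\mu=\nu_N(\cdot\,|\,\Omega_N)$ and $\nu_N(\Omega_N)\asymp n^{-1/2}$. If $\mu(F^2)=1$ we write $\mu_F=F^2\mu$, so that
\begin{equation}\label{e_gc_entropy}
\cH(\mu_F|\nu_N)\le\Ent(F^2)+\log n .
\end{equation}
The fluctuation field is
\[
\xi_N(h)=n^{-1/2}\sum_{x\in\T_N}h(x/N)(\eta_x-m_N).
\]

\begin{lemma}[Canonical estimates]\label{l_can}
For $X$ as in Lemma~\ref{l_gc},
\begin{equation}\label{e_second}
\mu_F\big((X-\nu_N(X))^2\big)\le C_g\big(1+\Ent(F^2)\big)\sum_xa_x^2 .
\end{equation}
Under $\mu$, the variables $\xi_N(h)$ with $h$ Riemann integrable converge jointly in law to a centered Gaussian field $\xi$ with $\E[\xi(h)^2]=\chi(m)\int(h-\int h)^2$.
\end{lemma}

\begin{proof}
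Splitting $X$ into two sums, we may assume that it depends only on $\eta_A$ with $|A|\le2n/3$. By Lemma~\ref{l_gc}(ii), the density $\nu_N(\Omega_N|\eta_A)/\nu_N(\Omega_N)$ is bounded. So the sub-Gaussian bound of Lemma~\ref{l_gc}(i) carries over to $\mu$, and the entropy inequality gives~\eqref{e_second}.

Under $\nu_N$, the variable $\xi_N(h)$ is asymptotically normal with variance $\chi(m)\int h^2$. This is the central limit theorem for exponentially mixing fields, obtained from~\eqref{e_ratio} by Bernstein's blocking argument. Fourier inversion gives
\[
\mu\big(e^{i\xi_N(h)}\big)=\int_{|t|\le\pi\sqrt n}\nu_N\big(e^{i\xi_N(h+t)}\big)\,dt\ \Big/\int_{|t|\le\pi\sqrt n}\nu_N\big(e^{i\xi_N(t)}\big)\,dt .
\]
The conditioning used for Lemma~\ref{l_gc}(ii) bounds both integrands by $C_he^{-t^2/C}$. Dominated convergence completes the proof.
\end{proof}

\section{The two-scale decomposition of the entropy}\label{s_two}

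Fix $M\ge2$. Divide $\T^d$ into the cubes $Q=(k+[0,1)^d)/M$, $k\in\{0,\dots,M-1\}^d$, and define the coarse-grained free energy
\[
U_M=\frac n{M^d}\sum_Qs\big(m+M^dn^{-1/2}\xi_N(\one_Q)\big).
\]
The main result of this section is the following bound. It is important that its error term does not grow with $N$.

\begin{proposition}[Two-scale estimate]\label{p_two}
For $\eps\in(0,1)$ and $\mu(F^2)=1$,
\[
(1-\eps)\Ent(F^2)\le\mu_F(U_M)+CM^{-2}\cE(F)+C_{M,\eps}.
\]
\end{proposition}

To make the blocks independent we separate them by thin corridors. Call $z\in\Z^d$ an admissible shift if its coordinates are multiples of $\lceil N^{1/3}\rceil$ in $[0,N^{2/3}]$. Put $K=\lfloor N/M\rfloor-r$ and $v=K^d$. To the cube $Q$ with index $k$ we associate the block
\[
B=z+\big(\lfloor k_iN/M\rfloor\big)_{i\le d}+\{1,\dots,K\}^d .
\]
It differs from $\T_N\cap NQ$ in at most $C_MnN^{-1/3}$ sites. Distinct blocks are at distance larger than $r$. The complement of the blocks is the corridor $\cC=\bigcup_{i\le d}\cC_i(z_i)$, where $\cC_i(z_i)$ consists of $M$ slabs of width at most $r+1$ orthogonal to $e_i$.

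Let $Y_B$ be the number of particles in $B$, and let $\cG$ be the $\sigma$-algebra generated by $\eta_\cC$ and all $Y_B$. Given $\cG$, the measure $\mu$ is a product of canonical measures on the blocks. Theorem~\ref{t_yau} and tensorization yield
\begin{equation}\label{e_cond}
\Ent(F^2)-\Ent\big(\mu(F^2|\cG)\big)\lesssim M^{-2}\cE(F).
\end{equation}
The left side is the average under $\mu_F$ of the relative entropy of $\mu_F(\cdot|\cG)$ with respect to $\mu(\cdot|\cG)$.

For the marginal we need three auxiliary results, which are proved in Section~\ref{s_two_aux}. The first says that a well-placed corridor carries almost no entropy.

\begin{lemma}[Choice of the corridor]\label{l_corridor}
For any probability measures $P_1,\dots,P_l$ on $\{0,1\}^{\T_N}$ there is an admissible shift with
\[
\sum_j\cH_\cC(P_j|\nu_N)\lesssim N^{-1/3}\sum_j\big(\cH(P_j|\nu_N)+1\big).
\]
\end{lemma}

\begin{lemma}[Local Cram\'er theorem]\label{l_cramer}
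Let $q_B(j|\zeta)=\nu_N(Y_B=j\,|\,\eta_\cC=\zeta)$, and let $\bar y_B(\zeta)$ be the mean of this law. For $\eps>0$, all $\zeta$ and all $0\le j\le v$,
\[
-\log q_B(j|\zeta)\le(1+\eps)\,v\,s\Big(m+\frac{j-\bar y_B(\zeta)}v\Big)+\frac12\log n+C .
\]
\end{lemma}

Single out a block $B_0$ and put $Y=(Y_B)_{B\ne B_0}$. On $\Omega_N$ the pair $(\eta_\cC,Y)$ determines $Y_{B_0}$. Let $p_F(\zeta,y)$, $y\in\Z^{M^d-1}$, be the law of this pair under $\mu_F$. The third lemma says that $p_F$ varies on the scale $\sqrt n$.

\begin{lemma}[Regularity of the marginal]\label{l_regular}
For each $B\ne B_0$, with $e_B$ the corresponding unit vector,
\[
\sum_{\zeta,y}\Big(\sqrt{p_F(\zeta,y+e_B)}-\sqrt{p_F(\zeta,y)}\Big)^2\le\frac{C_M}n\big(1+\Ent(F^2)+\cE(F)\big).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p_two}]
Write $t=\Ent(F^2)$. Choose the shift by Lemma~\ref{l_corridor} for the measure $\mu_F$. Let $\mathsf h$ be the conditional Shannon entropy of $Y$ given $\eta_\cC$ under $\mu_F$. Under $\nu_N$ the $Y_B$ are independent given $\eta_\cC$. Therefore
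\begin{equation}\label{e_chain}
\Ent\big(\mu(F^2|\cG)\big)=\cH_\cC(\mu_F|\nu_N)-\mathsf h-\sum_B\mu_F\big(\log q_B(Y_B|\eta_\cC)\big)+\log\nu_N(\Omega_N).
\end{equation}
By~\eqref{e_gc_entropy} the first term is at most $CN^{-1/3}(t+\log n)$. The last term is at most $C-\frac12\log n$.

We bound $\mathsf h$ from below. A probability $q$ on $\Z$ satisfies $\max q\le2\|\nabla\sqrt q\|_{\ell^2}$, so its Shannon entropy is at least $-\frac12\log(4\|\nabla\sqrt q\|_{\ell^2}^2)$. Moreover, $\mathsf h$ is at least the sum over $B\ne B_0$ of the entropies of $Y_B$ given $\eta_\cC$ and the other coordinates of $Y$. Jensen's inequality and Lemma~\ref{l_regular} give
\[
-\mathsf h\le\frac{M^d-1}2\Big(\log\big(1+t+\cE(F)\big)-\log n\Big)+C_M .
\]

For the third term we use Lemma~\ref{l_cramer} and the inequality
\[
s(x)\le(1+\eps)s(x')+C_\eps(x-x')^2\qquad(x,x'\in\R).
\]
It follows from Taylor's formula near $m$ and from uniform continuity elsewhere. We take $x=m+(Y_B-\bar y_B)/v$ and $x'=m+M^dn^{-1/2}\xi_N(\one_Q)$. Then
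\[
x-x'=\sum_ya_y(\eta_y-m_N)-\frac{\nu_N(Y_B|\eta_\cC)-\nu_N(Y_B)}v,\qquad\sum_ya_y^2\le\frac{C_MN^{-1/3}}n .
\]
Since $|\cC|\le C_Mn/N$, Lemma~\ref{l_gc}(i), the entropy inequality and~\eqref{e_gc_entropy} give $v\,\mu_F((x-x')^2)\le C_MN^{-1/3}(t+\log n)$. As $v\le n/M^d$, the third term in~\eqref{e_chain} is at most
\[
(1+\eps)^2\mu_F(U_M)+\frac{M^d}2\log n+C_{M,\eps}\big(1+N^{-1/3}t\big).
\]

The three multiples of $\log n$ cancel. The remaining logarithm is at most $\eps t+M^{-2}\cE(F)+C_{M,\eps}$. We add~\eqref{e_cond}, divide by $(1+\eps)^2$ and rename $\eps$.
\end{proof}

\subsection{Proofs of the auxiliary results}\label{s_two_aux}

\begin{proof}[Proof of Lemma~\ref{l_corridor}]
We choose the coordinates of $z$ in turn. Suppose $z_1,\dots,z_{i-1}$ are chosen, and let $A=\bigcup_{k<i}\cC_k(z_k)$. As $z_i$ runs through its $\asymp N^{1/3}$ values, the sets $\cC_i(z_i)\setminus A$ are at mutual distance $\gtrsim N^{1/3}$. By~\eqref{e_ratio}, the joint law of their configurations under $\nu_N(\cdot|\eta_A)$ is at most twice the product of its marginals. Relative entropy with respect to a product measure is superadditive. Hence
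\[
\sum_{z_i}\Big(\cH_{A\cup\cC_i(z_i)}(P_j|\nu_N)-\cH_A(P_j|\nu_N)\Big)\le\cH(P_j|\nu_N)+\log2 .
\]
We sum over $j$ and take the best $z_i$. Adding the $d$ increments proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l_cramer}]
Let $\psi$ be the logarithmic moment generating function of $q_B(\cdot|\zeta)$ and $\psi^*$ its Legendre transform. For $0<j<v$, Cram\'er's change of measure gives
\begin{equation}\label{e_cramer}
-\log q_B(j|\zeta)=\psi^*(j)-\log\nu^{\zeta,\lambda}_B(Y_B=j),
\end{equation}
where $\lambda$ is chosen so that $Y_B$ has mean $j$. By Lemma~\ref{l_gc}(ii), the right side lies between $\psi^*(j)$ and $\psi^*(j)+\frac12\log n+C$. By~\eqref{e_mix} and~\eqref{e_cov}, $\psi'(t)/v$ and $\psi''(t)/v$ converge to the density and the compressibility at chemical potential $\lambda(m)+t$. The convergence is uniform in $\zeta$ and locally uniform in $t$.

Both $\psi^*$ and its derivative vanish at $\bar y_B$, and $s''=1/\chi$. So there is $\delta>0$ such that $\psi^*(j)\le(1+\eps)vs(m+(j-\bar y_B)/v)$ for $|j-\bar y_B|\le\delta v$. This proves the claim for those $j$.

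For the other $j$, the value of $s$ in the claim is bounded below by a positive constant. It therefore suffices that $-v^{-1}\log q_B(j|\zeta)-s(j/v)\to0$ uniformly in $j$ and $\zeta$. For $j/v$ in a compact subset of $(0,1)$ this follows from~\eqref{e_cramer}. It extends to all $j$ by Lemma~\ref{l_gc}(iii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l_regular}]
We compare the moves of a particle from $B_0$ to $B$ with the reverse moves. Put
\[
\Gamma=\sum_{x\in B_0}\eta_x\sum_{x'\in B}(1-\eta_{x'}),\qquad
\Gamma'=\sum_{x\in B_0}(1-\eta_x)R_x\sum_{x'\in B}\eta_{x'}R_{x'},
\]
and $\Gamma_0=v^2m_N(1-m_N)$. We have $\nu_N((1-\eta_x)R_x)=e^{-\lambda_N}m_N$ and $\nu_N(\eta_xR_x)=e^{\lambda_N}(1-m_N)$. So for both $\Gamma$ and $\Gamma'$ the product of the means of the two factors is $\Gamma_0$. Applying~\eqref{e_second} to each factor gives
\begin{equation}\label{e_Gamma}
\mu_F\Big(\big(\sqrt\Gamma-\sqrt{\Gamma_0}\big)^2+\big(\sqrt{\Gamma'}-\sqrt{\Gamma_0}\big)^2\Big)\le C_M\,n\big(1+\Ent(F^2)\big).
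\end{equation}
Let $\one_{\zeta,y}$ be the indicator of $\{\eta_\cC=\zeta,\,Y=y\}$. Since $\dist(B_0,B)>r$, the change of variables $\eta\mapsto\eta^{xx'}$ shows that
\begin{align*}
\mu_F(\Gamma\one_{\zeta,y})&=\sum_{x\in B_0,\,x'\in B}\mu\big(\eta_x(1-\eta_{x'})\one_{\zeta,y}\,F(\eta)^2\big),\\
\mu_F(\Gamma'\one_{\zeta,y+e_B})&=\sum_{x\in B_0,\,x'\in B}\mu\big(\eta_x(1-\eta_{x'})\one_{\zeta,y}\,F(\eta^{xx'})^2\big).
\end{align*}
Consider the square roots of these two expressions as functions of $(\zeta,y)$. By the triangle inequality and~\eqref{e_mpl}, their squared $\ell^2$ distance is at most $Cn\cE(F)$. Their squared distances to $\sqrt{\Gamma_0p_F(\zeta,y)}$ and $\sqrt{\Gamma_0p_F(\zeta,y+e_B)}$, respectively, are bounded by~\eqref{e_Gamma}. Division by $\Gamma_0\ge n^2/C_M$ gives the claim.
\end{proof}

\subsection{Two further consequences of the decomposition}

The first consequence is a version of the replacement lemma of~\cite{GPV88}.

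\begin{lemma}[Local equilibrium]\label{l_replace}
Let $\mu(F_N^2)=1$ and $\cE(F_N)\lesssim n$. Suppose there is $\rho:\T^d\to[0,1]$ such that $n^{-1}\sum_{x\in NQ}\eta_x\to\int_Q\rho$ in $\mu_{F_N}$-probability for every cube $Q$. Then for continuous $G$ on $\T^d$ and continuous $g$ on $\{0,1\}^{\Z^d}$,
\[
\frac1n\sum_xG(x/N)\,\mu_{F_N}(\tau_xg)\longrightarrow\int_{\T^d}G(u)\,\nu_{\rho(u)}(g)\,du .
\]
\end{lemma}

\begin{proof}
By uniform approximation we may take $g$ local. Use the shift $z=0$ and put
\[
X=\sum_B\sum_{x\in B}G(x/N)\big(\tau_xg-\nu_{Y_B/v}(g)\big).
\]
By Lemma~\ref{l_gc}(ii), $\mu(\cdot|\cG)$ is at most $e^{o(n)}$ times the product of the grand canonical measures on the blocks with means $Y_B$. (Empty and full blocks are deterministic.) Under this product, $X$ has mean $o(n)$ by~\eqref{e_mix} and the uniform continuity of $\rho\mapsto\nu_\rho(g)$. Lemma~\ref{l_gc}(i) now gives $\log\mu(e^{\pm X/M}|\cG)\le C_{G,g}n/M^2+o(n)$. The entropy inequality and~\eqref{e_cond} yield $|\mu_{F_N}(X)|\le C_{G,g}n/M+o(n)$. Finally, $Y_B/v$ converges in probability to the average of $\rho$ over $Q$. We let $N\to\infty$ and then $M\to\infty$.
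\end{proof}

The second consequence is that functions of bounded energy depend, in the limit, only on the fluctuation field. Let $h_1,h_2,\dots$ be the orthonormal basis of the mean-zero functions in $L^2(\T^d)$ formed by the functions $\sqrt2\cos(2\pi k\cdot u)$ and $\sqrt2\sin(2\pi k\cdot u)$. The variables $\xi_j=\xi(h_j)$ are independent Gaussians of variance $\chi(m)$.

\begin{lemma}[Compactness]\label{l_compact}
Let $\|g_N\|_\infty+\cE(g_N)\le C$. If $(g_N,(\xi_N(h_j))_j)$ converges in law under $\mu$ to $(g,(\xi_j)_j)$, then $g$ is almost surely a function of $(\xi_j)_j$.
\end{lemma}

\begin{proof}
After an affine change we may assume $g_N=F^2$ with $\mu(F^2)=1$, $F>0$ and $\frac12\le F^2\le2$. Then $\cE(F)\le C$. Fix $M$ and $\delta>0$. Partition $\R^{M^d-1}$ into cells of side $\delta$, and merge all but finitely many of them into a single cell. Let $S$ be the cell containing $(\xi_N(\one_Q))_Q$, where the cube of $B_0$ is omitted. By Lemma~\ref{l_can}, each value of $S$ has a positive limiting probability. We arrange that this probability is below $\delta$ for the merged cell.

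Let $S'$ be the cell containing $n^{-1/2}(Y_B-m_Nv)_{B\ne B_0}$. By Lemma~\ref{l_can}, $\mu(S\ne S')\to0$ uniformly over admissible shifts. We choose the shift by Lemma~\ref{l_corridor} for the finitely many measures $\mu(\cdot|S=k)$ and $\mu_F(\cdot|S=k)$. They do not depend on the shift, and their entropies relative to $\nu_N$ are $O(\log n)$. By Pinsker's inequality, their marginals on $\cC$ are within $o(1)$ of each other in total variation. Consequently
\begin{equation}\label{e_forget}
\|\mu(g_N|\eta_\cC,S)-\mu(g_N|S)\|_{L^1(\mu)}\to0 .
\end{equation}

By~\eqref{e_cond} and Pinsker's inequality, $g_N$ is within $C/M$ of $\mu(g_N|\cG)=p_F/p_1$ in $L^1(\mu)$. Lemma~\ref{l_regular} and the Cauchy--Schwarz inequality bound the $\ell^1$ norms of the gradients in $y$ of $p_F$ and $p_1$ by $C_Mn^{-1/2}$. Let $\bar p_F$ and $\bar p_1$ be the averages in $y$ over the cells before merging, which have side $\delta\sqrt n$ in these coordinates. Then $\|p_F-\bar p_F\|_{\ell^1}+\|p_1-\bar p_1\|_{\ell^1}\le C_M\delta$. Since $\bar p_F\le2\bar p_1$,
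\[
\sum p_1\,\big|p_F/p_1-\bar p_F/\bar p_1\big|\le\|p_F-\bar p_F\|_{\ell^1}+2\|p_1-\bar p_1\|_{\ell^1}\le C_M\delta .
\]
Thus $g_N$ is within $C/M+C_M\delta+o(1)$ of a function of $(\eta_\cC,S')$ with values in $[0,2]$. We may replace $S'$ by $S$, and then~\eqref{e_forget} gives
\[
\limsup_{N\to\infty}\|g_N-\mu(g_N|S)\|_{L^1(\mu)}\le C/M+C_M\delta .
\]
Pass to a subsequence along which $(g_N,S,(\xi_N(h_j))_j)$ converges in law. The limit of $S$ is a function of the $\xi(\one_Q)$, hence of $(\xi_j)_j$. So $g$ is within $C/M+C_M\delta$ in $L^1$ of a function of $(\xi_j)_j$. Let $\delta\to0$ and then $M\to\infty$.
\end{proof}

\section{A representation of the diffusion matrix by flows}\label{s_flows}

Formula~\eqref{e_D} is suited to upper bounds on the Dirichlet form. For lower bounds we need its dual, which is a form of Thomson's principle. Dual formulas in finite boxes are used for product measures in~\cite{FGW24}. For Gibbs measures we construct flows on the whole lattice.

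\begin{definition}[Flows]
A local flow is a family $V=(V_b)$ of local functions, only finitely many of them non-zero, with $V_b(\eta^b)=-V_b(\eta)$. We put
\[
\nabla^*V=-\sum_bc_bV_b,\qquad\bar V_i=\sum_y\tau_{-y}V_{b_i+y}.
\]
We denote by $\cZ$ the space of local flows with $\nabla^*V=0$.
\end{definition}

For $P=\mu$ and for $P=\nu_\rho$, detailed balance gives
\begin{equation}\label{e_ibp}
P(G\,\nabla^*V)=\frac12\sum_bP(c_bV_b\nabla_bG).
\end{equation}

\begin{lemma}[The density gradient is a divergence]\label{l_flow}
For each $i\le d$ there are local flows $V^{i,l}$, $l\ge1$, involving only bonds and sites within distance $C2^l$ of the origin, such that
\[
\sum_b\|V_b^{i,l+1}-V_b^{i,l}\|_\infty+\|\nabla^*V^{i,l}-(\eta_{e_i}-\eta_0)\|_\infty\le Ce^{-2^l/C}.
\]
\end{lemma}

We write $V^i=\lim_lV^{i,l}$ and $V^q=\sum_iq_iV^i$ for $q\in\R^d$. The components of $\bar V^q$ are continuous functions of $\eta$.

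\begin{lemma}[Dual formula]\label{l_dual}
The matrix $D$ is continuous on $(0,1)$ and $D/\chi\ge1/C$. For $\rho\in(0,1)$, $p,q\in\R^d$, local $g$ and $Z\in\cZ$,
\begin{equation}\label{e_pair}
\langle\bar V^q+\bar Z,\omega^{p,g}\rangle_\rho=\chi(\rho)\,p\cdot q .
\end{equation}
Moreover,
\begin{equation}\label{e_dual}
\inf_{Z\in\cZ}\|\bar V^q+\bar Z\|_\rho^2=\chi(\rho)\,q\cdot D(\rho)^{-1}q .
\end{equation}
\end{lemma}

We prove both lemmas in Section~\ref{s_flows_aux}. First we explain how they are used on the torus. A \emph{test flow} is a finite sum
\[
\bV(u)=V^{\theta(u)}+\sum_jG_j(u)Z^j,\qquad u\in\T^d,
\]
with a smooth vector field $\theta$, smooth functions $G_j$ and $Z^j\in\cZ$. Let $\bV^N$ be obtained by replacing $V^i$ with $V^{i,l}$, where $2^l\asymp\sqrt N$. Define a flow on $\T_N$ by $J_b=\sum_x\tau_x\bV^N_{b-x}(x/N)$. By Lemma~\ref{l_flow}, uniformly in $x$ and $\eta$,
\begin{equation}\label{e_J}
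J_{b_i+x}=\tau_x\bar\bV_i(x/N)+o(1).
\end{equation}
Also $\nabla^*J=\sum_{x,i}\theta_i(x/N)(\eta_{x+e_i}-\eta_x)+O(ne^{-\sqrt N/C})$. Summation by parts and~\eqref{e_ibp} give, uniformly in $G$,
\begin{equation}\label{e_key}
\mu\big(G\,\xi_N(h_N^\theta)\big)=\frac N{2\sqrt n}\sum_b\mu(c_bJ_b\nabla_bG)+o(1)\,\mu(|G|),
\end{equation}
where $h_N^\theta(u)=N\sum_i(\theta_i(u-e_i/N)-\theta_i(u))=-\Div\theta(u)+O(1/N)$.

\subsection{Proofs of the auxiliary results}\label{s_flows_aux}

Lemma~\ref{l_flow} rests on the fact that a canonical measure is almost translation invariant far from the boundary.

\begin{lemma}\label{l_flat}
Let $P$ be any canonical measure on $\Lambda_L=\{-L,\dots,L\}^d$, and let $W=\eta_{e_i}-\eta_0$. Then $|P(W)|\le Ce^{-L/C}$.
\end{lemma}

\begin{proof}
Let $L\ge2$, let $\zeta$ be the boundary condition and $j$ the number of particles. Exchanging particles and holes if necessary, we assume $j\le|\Lambda_L|/2$.

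Suppose first that $j\le L/(2r)$. Give each site $x$ a fugacity $z_x$, and let $\Xi$ be the partition function, normalized by $\Xi(0)=1$. The weights factorize over groups of particles at distance larger than $r$. Hence only monomials whose support is connected by steps of length at most $r$ occur in the power series of $\log\Xi$. So the terms of degree at most $j$ in $z_x\partial_{z_x}\log\Xi$, for $x\in\{0,e_i\}$, do not involve the boundary. By translation invariance, the mean of $W$ at constant fugacity $z$ is $O(z^{j+1})$. Multiplying by $\Xi$ and reading off the coefficient of $z^j$ gives $P(W)=0$.

Now let $j>L/(2r)$. Let $\nu=\nu^{\zeta,\lambda}_{\Lambda_L}$ have mean particle number $j$. In the notation of Lemma~\ref{l_gc} we have $\sigma^2\gtrsim L$. Consider the entire function
\[
\phi(z)=\nu\big(We^{z(Y-j)/\sigma}\big)
\]
on the disc of radius $\ell=\delta\sqrt L$, where $\delta$ is so small that $\ell\le\sigma$. The variance bound in Lemma~\ref{l_gc}(ii) gives $|\phi(z)|\le\nu(e^{\operatorname{Re}z\,(Y-j)/\sigma})\le e^{C\ell^2}$ there. By~\eqref{e_mix} and the translation invariance of $\nu_\rho$, the mean of $W$ is $O(e^{-L/C})$ at every real chemical potential. Hence $|\phi|\le Ce^{C\ell^2-L/C}$ on the real diameter.

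Seen from $iy$ with $|y|\le\ell/2$, the diameter has harmonic measure at least $1/3$ in the half disc. The two-constants theorem gives $|\phi(iy)|\le Ce^{C\ell^2-L/(3C)}$. We fix $\delta$ so small that this is exponentially small in $L$. For $\ell/2\le|y|\le\pi\sigma$, Lemma~\ref{l_gc}(ii) gives $|\phi(iy)|\lesssim e^{-\ell^2/C}$. By Fourier inversion, $|\nu(W\one_{Y=j})|\le Ce^{-L/C}$. We divide by $\nu(Y=j)\gtrsim L^{-d/2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l_flow}]
Let $W_0=\eta_{e_i}-\eta_0$. For $l\ge1$ and $L=2^l$, let $W_l$ be the conditional expectation of $W_0$ given the spins outside $\Lambda_L$ and the number of particles inside. It is a local function, and $\|W_l\|_\infty\le Ce^{-L/C}$ by Lemma~\ref{l_flat}. The difference $W_{l-1}-W_l$ has mean zero under every canonical measure on $\Lambda_L$. So there is a local function $u_l$, with mean zero under these measures, such that
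\[
-\sum_{b\subset\Lambda_L}c_b\nabla_bu_l=W_{l-1}-W_l .
\]
By Theorem~\ref{t_yau} this generator has a gap $\gtrsim L^{-2}$, and each configuration has probability at least $e^{-CL^d}$. On mean-zero functions, its semigroup therefore has $L^\infty$ norm at most $\min(1,e^{CL^d-t/(CL^2)})$. Integration in $t$ gives $\|u_l\|_\infty\lesssim L^{d+2}\|W_{l-1}-W_l\|_\infty$. The flows
\[
V_b^{i,l}=\sum_{k\le l}\one\{b\subset\Lambda_{2^k}\}\nabla_bu_k
\]
satisfy $\nabla^*V^{i,l}=W_0-W_l$ and have the stated properties.
\end{proof}

For the dual formula we need the main structural result of the non-gradient method. A \emph{form} is a tuple $\omega\in L^2(\nu_\rho)^d$ with $\omega_i(\eta^{b_i})=-\omega_i(\eta)$. We extend it to all bonds by $\omega_{b_i+x}=\tau_x\omega_i$. It is \emph{closed} if, almost surely, its sum along every finite sequence of exchanges that returns to the starting configuration is zero.

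\begin{theorem}[Varadhan and Yau~\cite{VY97}]\label{t_VY}
For $\rho\in(0,1)$, every closed form is a limit in $L^2(\nu_\rho)^d$ of forms $\omega^{p,g}$ with $p\in\R^d$ and $g$ local.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{l_dual}]
For a local flow $V$ and a form $\omega$, translation invariance gives $\langle\bar V,\omega\rangle_\rho=\frac12\sum_b\nu_\rho(c_bV_b\omega_b)$. By~\eqref{e_ibp},
\[
\langle\bar V,\omega^{p,g}\rangle_\rho=\sum_x\Cov_{\nu_\rho}\big(\nabla^*V,\,(p\cdot x)\eta_x+\tau_xg\big).
\]
This vanishes for $V\in\cZ$. With $\eta_{e_i}-\eta_0$ in place of $\nabla^*V$, shifting the summation index shows that the sum equals $\chi p_i$. For $V=V^{i,l}$ the remainder contributes at most $C_{p,g}2^{l(d+1)}\|W_l\|_\infty$ by~\eqref{e_mix}. Letting $l\to\infty$ proves~\eqref{e_pair}.

The Cauchy--Schwarz inequality now gives
\begin{equation}\label{e_CS}
\chi\,(p\cdot q)^2\le\|\bar V^q+\bar Z\|_\rho^2\;p\cdot Dp .
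\end{equation}
The choice $Z=0$, $q=p$ yields $D/\chi\ge1/C$. The choice $p=D^{-1}q$ yields ``$\ge$'' in~\eqref{e_dual}.

For the other inequality we check that a form $\omega$ orthogonal to all $\bar Z$ is closed. Let $\eta^{(0)},\dots,\eta^{(k)}=\eta^{(0)}$ be a cycle of configurations in a cube $\Lambda$, whose $l$-th step is an exchange along the bond $b(l)$. Let $\phi$ be a local function of the spins outside $\Lambda$, and let $H_\Lambda=\sum_{A\cap\Lambda\ne\emptyset}\Phi_A$. Then
\[
Z_b=\phi\,\frac{e^{H_\Lambda}}{c_b}\sum_{l:\,b(l)=b}\Big(\one\{\eta_\Lambda=\eta^{(l-1)}\}-\one\{\eta_\Lambda=\eta^{(l)}\}\Big)
\]
defines an element of $\cZ$. The product $\langle\bar Z,\omega\rangle_\rho$ is the expectation of $\phi$ times the sum of $\omega$ along the cycle times a positive local function of the outside spins. As $\phi$ is arbitrary, that sum vanishes almost surely.

The infimum in~\eqref{e_dual} is the squared norm of the projection of $\bar V^q$ onto the orthogonal complement of the $\bar Z$. By Theorem~\ref{t_VY} and~\eqref{e_pair}, it is at most
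\[
\sup_{p,g}\big(2\langle\bar V^q,\omega^{p,g}\rangle_\rho-\|\omega^{p,g}\|_\rho^2\big)=\chi\sup_p\big(2p\cdot q-p\cdot Dp\big)=\chi\,q\cdot D^{-1}q .
\]
Finally, \eqref{e_D} and~\eqref{e_dual} express the quadratic forms $D$ and $D^{-1}$ as infima of continuous functions of $\rho$. Both are upper semicontinuous, so $D$ is continuous.
\end{proof}

\section{Proof of Propositions~\ref{p_upper}, \ref{p_defect} and~\ref{p_bounded}}\label{s_props}

\subsection{Proof of Proposition~\ref{p_upper}: Upper bounds}

Let $\rho:\T^d\to(0,1)$ and $h:\T^d\to\R$ be smooth, and let $\eps>0$. At each point $u$ choose a nearly optimal $g$ in~\eqref{e_D} for $\rho(u)$ and $p=\nabla h(u)$. By continuity of $D$ it stays nearly optimal near $u$. A partition of unity $(G_j)$ and convexity then give finitely many local functions $g_j$ such that $\omega(u)=\omega^{\nabla h(u),\sum_jG_j(u)g_j}$ satisfies
\begin{equation}\label{e_recovery}
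\int\|\omega(u)\|_{\rho(u)}^2\,du\le\int\chi(\rho)\nabla h\cdot D(\rho)\nabla h+\eps .
\end{equation}
The function
\[
X=\sum_xh(x/N)\eta_x+\frac1N\sum_{x,j}G_j(x/N)\tau_xg_j
\]
satisfies $N\nabla_{b_i+x}X=\tau_x\omega_i(x/N)+O(1/N)$.

For the gap, take $\rho\equiv m$ and $h=\sqrt2\cos(2\pi k\cdot u)$, where $k$ attains $\gamma_*$. By Lemma~\ref{l_can}, we have $\liminf\Var_\mu(X)/n\ge\chi(m)$ and $\lim\cE(X)/n\le\chi(m)\gamma_*+\eps$. Hence $\limsup\gamma_N\le\gamma_*$.

For the entropy, let $\rho$ be non-constant with mean $m$. Put $h=s'(\rho)$ and $f=e^X/\mu(e^X)$. Let $\nu^t$ be the grand canonical measure on $\T_N$ with chemical potentials $\lambda_N+th(x/N)$, and define $\rho_t$ by $\lambda(\rho_t)=\lambda(m)+th$. Then $\rho_1=\rho$. By~\eqref{e_mix} and Lemma~\ref{l_gc}(i), for continuous $G$ and local $g$,
\begin{equation}\label{e_lln}
\frac1n\sum_xG(x/N)\tau_xg\longrightarrow\int G\,\nu_{\rho_t}(g)\qquad\text{under }\nu^t,
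\end{equation}
and deviations of fixed size have probability exponentially small in $n$. The most likely particle number under $\nu^1$ is therefore $k_N+o(n)$, and Lemma~\ref{l_gc}(iii) gives $\nu^1(\Omega_N)=e^{o(n)}$. The second sum in $X$ is $o(n)$. Thus $f\mu=e^{o(n)}\nu^1$ uniformly on $\Omega_N$, and~\eqref{e_lln} with $t=1$ also holds under $f\mu$. Furthermore,
\[
\log\mu(e^X)=\int_0^1\sum_xh(x/N)\,\nu^t(\eta_x)\,dt+o(n).
\]
We conclude that $\Ent(f)/n\to\int\big(h\rho-\int_0^1h\rho_t\,dt\big)=\cS(\rho)$, and that
\[
\frac1n\cE(f,\log f)=\frac{N^2}{2n}\sum_b\mu\big(fc_b\,(e^{\nabla_bX}-1)\nabla_bX\big)\longrightarrow\int\|\omega(u)\|_{\rho(u)}^2\,du .
\]
Since $\nabla h=\nabla\rho/\chi(\rho)$, the last integral is at most $\cI(\rho)+\eps$ by~\eqref{e_recovery}. Hence $\limsup\tilde\alpha_N\le\alpha_*$.\qed

\subsection{Proof of Proposition~\ref{p_defect}: Sharp LSI with a defect}

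Suppose the claim fails for some $\alpha<\alpha_*$. Then along a subsequence there are $F_N$ with $\mu(F_N^2)=1$ and
\begin{equation}\label{e_contra}
\alpha\Ent(F_N^2)-2\,\cE(F_N)\to\infty .
\end{equation}
From $F_N$ we will extract a profile that contradicts the definition of $\alpha_*$.

\medskip
\emph{Step 1: Localization.} We use the IMS formula (cf.~\cite{CFKS87}). Let $\psi$ be smooth and supported in $[-1,1]$, with $\sum_{k\in\Z}\psi(\cdot-k)^2=1$. For $k\in\Z^l$ put $\psi_k=\prod_{j\le l}\psi(\xi_N(h_j)-k_j)$. Since the $h_j$ are smooth, $\sum_k(\nabla_b\psi_k)^2\le C_l/(N^2n)$. For $\mu(F^2)=1$ this gives
\[
\sum_k\cE(\psi_kF)=\cE(F)+\frac{N^2}2\sum_b\mu\Big(c_bF(\eta)F(\eta^b)\sum_k(\nabla_b\psi_k)^2\Big)\le\cE(F)+C_l .
\]
The entropy is convex and homogeneous, so $\Ent(F^2)\le\sum_k\Ent(\psi_k^2F^2)$. Hence we can replace $F_N$ by one of the normalized functions $\psi_kF_N$ and lose at most $2C_l$ in~\eqref{e_contra}. We let $l=l_N\to\infty$ slowly. Then~\eqref{e_contra} still holds, and for each $j$ and large $N$ the variable $\xi_N(h_j)$ lies in an interval of length $2$ on the support of $F_N$.

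Put $t_N=\Ent(F_N^2)$. Then $t_N\to\infty$, $t_N\lesssim n$ and $2\,\cE(F_N)\le\alpha t_N$. Along a subsequence $\delta_N:=\sqrt{t_N/n}$ converges to some $\delta\ge0$. By~\eqref{e_second},
\begin{equation}\label{e_L2}
\limsup_{N\to\infty}t_N^{-1}\mu_{F_N}\big(\xi_N(h)^2\big)\lesssim\|h\|_{L^2}^2
\end{equation}
for Riemann integrable $h$. Along a further subsequence each $\xi_N(h_j)/\sqrt{t_N}$ converges to a constant. By~\eqref{e_L2}, these constants are the coefficients of a mean-zero function $w\in L^2(\T^d)$, and
\begin{equation}\label{e_profile}
\xi_N(h)/\sqrt{t_N}\longrightarrow\int wh\qquad\text{in }L^2(\mu_{F_N})
\end{equation}
for all Riemann integrable $h$. In particular $\rho=m+\delta w$ takes values in $[0,1]$, and Lemma~\ref{l_replace} applies with this $\rho$.

\medskip
\emph{Step 2: The entropy.} Put $s_\delta(x)=\delta^{-2}s(m+\delta x)$ for $\delta>0$, and $s_0(x)=x^2/(2\chi(m))$. Then $s_{\delta_N}\to s_\delta$ locally uniformly, and $s_{\delta_N}(x)\lesssim x^2$. By~\eqref{e_profile} and Jensen's inequality,
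\[
t_N^{-1}\mu_{F_N}(U_M)\longrightarrow M^{-d}\sum_Qs_\delta\Big(M^d\int_Qw\Big)\le\int s_\delta(w).
\]
We divide Proposition~\ref{p_two} by $t_N$ and let $N\to\infty$. Then we let $\eps\to0$ and $M\to\infty$. The result is
\begin{equation}\label{e_S}
\int s_\delta(w)\ge1 .
\end{equation}

\medskip
\emph{Step 3: The Dirichlet form.} Let $\bV$ be a test flow, and take $G=F_N^2$ in~\eqref{e_key}. By detailed balance and the Cauchy--Schwarz inequality,
\[
\frac N{2\sqrt n}\sum_b\mu(c_bJ_b\nabla_bF_N^2)=\frac N{\sqrt n}\sum_b\mu(c_bJ_bF_N\nabla_bF_N)\le\Big(\frac{2\,\cE(F_N)}n\sum_b\mu_{F_N}(c_bJ_b^2)\Big)^{1/2}.
\]
We divide by $\sqrt{t_N}$. On the left side of~\eqref{e_key} we use~\eqref{e_second} and~\eqref{e_profile}, and on the right side~\eqref{e_J} and Lemma~\ref{l_replace}. This gives
\begin{equation}\label{e_test}
-\int w\Div\theta\le\Big(2\alpha\int\|\bar\bV(u)\|_{\rho(u)}^2\,du\Big)^{1/2}.
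\end{equation}
For $G_j=0$ the right side is $\lesssim\|\theta\|_{L^2}$. Hence $w\in H^1(\T^d)$, and the left side equals $\int\theta\cdot\nabla w$. In this form~\eqref{e_test} extends by density to $\theta,G_j\in L^2$.

Let $A_\eps=\{\eps\le\rho\le1-\eps\}$. Let $\theta$ take finitely many values and vanish outside $A_\eps$. By continuity and compactness, finitely many $Z\in\cZ$ suffice to approximate the infimum~\eqref{e_dual} to a given accuracy, for these values of $q$ and all densities in $[\eps,1-\eps]$. Taking indicator functions for the $G_j$, we obtain
\[
\int\theta\cdot\nabla w\le\Big(2\alpha\int_{A_\eps}\chi(\rho)\,\theta\cdot D(\rho)^{-1}\theta\Big)^{1/2}.
\]
By density we may take $\theta=\one_{A_\eps}D(\rho)\nabla w/\chi(\rho)$. Thus, for every $\eps>0$,
\begin{equation}\label{e_I}
\int_{A_\eps}\frac{\nabla w\cdot D(\rho)\nabla w}{\chi(\rho)}\le2\alpha .
\end{equation}

\medskip
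\emph{Step 4: Conclusion.} If $\delta=0$, then $\rho\equiv m$. By~\eqref{e_S} and~\eqref{e_I},
\[
2\gamma_*\le\gamma_*\|w\|_{L^2}^2/\chi(m)\le2\alpha,
\]
which contradicts $\alpha<\alpha_*\le\gamma_*$.

If $\delta>0$, then $\cS(\rho)\ge\delta^2$ by~\eqref{e_S}, so $\rho$ is not constant. Truncate $\rho$ slightly above its essential infimum and slightly below its essential supremum, in such a way that the mean is preserved. The result $\tilde\rho$ takes values in a compact subset of $(0,1)$. By~\eqref{e_I} we have $\cI(\tilde\rho)\le2\alpha\delta^2$, while $\cS(\tilde\rho)$ is as close to $\cS(\rho)$ as we wish. Since $D/\chi$ is continuous, both functionals converge under mollification of $\tilde\rho$. Hence $\alpha_*\le\alpha$, again a contradiction.\qed

\subsection{Proof of Proposition~\ref{p_bounded}: Bounded functions}

In this proof $\chi=\chi(m)$ and $D=D(m)$. Passing to a subsequence, we may assume that $\cE(g_N)$ converges to its lower limit $\cE_\infty<\infty$ and that Lemma~\ref{l_compact} applies. Put $\theta^j=D\nabla h_j$. Then $-\Div\theta^j=\kappa_jh_j$ with eigenvalues $\kappa_j\ge\gamma_*$.

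The infimum in~\eqref{e_dual} is given by an orthogonal projection, which is linear in $q$. So for $\eps>0$ there are $Z^1,\dots,Z^d\in\cZ$ with
\[
\Big\|\sum_iq_i(\bar V^i+\bar Z^i)\Big\|_m^2\le(1+\eps)\chi\,q\cdot D^{-1}q\qquad\text{for all }q.
\]
Let $J^j$ be the flow on $\T_N$ associated with the test flow $\bV^j=\sum_i\theta_i^j(V^i+Z^i)$.

Fix $l$ and $\phi_1,\dots,\phi_l\in C_c^\infty(\R^l)$, which we evaluate at $(\xi_N(h_k))_{k\le l}$. We take $G=g_N\phi_j$ in~\eqref{e_key}. The product rule and detailed balance give
\begin{equation}\label{e_clt_ibp}
\kappa_j\,\mu\big(g_N\phi_j\xi_N(h_j)\big)=\frac N{2\sqrt n}\sum_b\mu\big(c_bJ_b^j\phi_j\nabla_bg_N\big)+\frac N{2\sqrt n}\sum_b\mu\big(c_bJ_b^jg_N\nabla_b\phi_j\big)+o(1).
\end{equation}
By Taylor's formula, uniformly in $x$ and $\eta$,
\[
N\sqrt n\,\nabla_{b_i+x}\phi_j=\sum_{k\le l}\partial_k\phi_j\;\partial_ih_k(x/N)\,(\eta_x-\eta_{x+e_i})+o(1).
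\]
By~\eqref{e_second}, spatial averages of continuous functions of $\eta$ converge in $L^2(\mu)$ to their means under $\nu_m$. With~\eqref{e_J} and~\eqref{e_pair}, the second sum in~\eqref{e_clt_ibp} therefore converges to
\[
\sum_k\E[g\,\partial_k\phi_j]\int\langle\bar\bV^j(u),\omega^{\nabla h_k(u),0}\rangle_m\,du
=\chi\sum_k\E[g\,\partial_k\phi_j]\int\theta^j\cdot\nabla h_k=\chi\kappa_j\E[g\,\partial_j\phi_j].
\]
In the same way,
\[
\lim_{N\to\infty}\frac1{2n}\sum_b\mu\Big(c_b\Big(\sum_j\phi_jJ_b^j\Big)^2\Big)\le(1+\eps)\chi\sum_j\kappa_j\E[\phi_j^2].
\]
We sum~\eqref{e_clt_ibp} over $j$, apply the Cauchy--Schwarz inequality to the first sum, and let $N\to\infty$ and $\eps\to0$. This yields
\[
\sum_{j\le l}\kappa_j\E\big[g\,(\xi_j\phi_j-\chi\partial_j\phi_j)\big]\le\Big(\cE_\infty\,\chi\sum_{j\le l}\kappa_j\E[\phi_j^2]\Big)^{1/2}.
\]
By Gaussian integration by parts, this says that $g^{(l)}=\E[g|\xi_1,\dots,\xi_l]$ has weak derivatives with $\chi\sum_j\kappa_j\E[(\partial_jg^{(l)})^2]\le\cE_\infty$. The Gaussian Poincar\'e inequality and the Gaussian LSI~\cite{Gro75} give
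\[
\gamma_*\Var(g^{(l)})\le\cE_\infty,\qquad\gamma_*\Ent\big((g^{(l)})^2\big)\le2\,\cE_\infty,
\]
where variance and entropy refer to the limiting law. By Lemma~\ref{l_compact} and martingale convergence, $g^{(l)}\to g$ boundedly and almost surely. So the same bounds hold for $g$. Since the $g_N$ are uniformly bounded, $\Var_\mu(g_N)\to\Var(g)$ and $\Ent(g_N^2)\to\Ent(g^2)$.\qed

\section{Proof of Theorem~\ref{t_ratio}}\label{s_ratio}

We choose rates that are large only where the local density is close to $m$. Since $H=0$, the measures $\nu_\rho$ are Bernoulli products and $\chi(\rho)=\rho(1-\rho)$. Let $A\ge1$. Let $\bar\eta_b$ be the average of $\eta$ over the sites within distance $\ell$ of $b$, the two sites of $b$ excluded. The rates
\[
c_b=1+A\,\one\{|\bar\eta_b-m|\le1/A\}
\]
satisfy detailed balance. By Chebyshev's inequality we can choose $\ell=\ell(A)$ so large that $\nu_m(1/c_b)\le2/A$, and $\nu_\rho(c_b)\le2$ whenever $|\rho-m|\ge2/A$.

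The local flow with the single component $V_{b_i}=(\eta_0-\eta_{e_i})/c_{b_i}$ has $\nabla^*V=\eta_{e_i}-\eta_0$. It may therefore serve as $V^i$. Then $\|\bar V^q\|_m^2=\chi(m)\nu_m(1/c_b)|q|^2$, and~\eqref{e_CS} gives $D(m)\ge A/2$. Hence $\gamma_*\ge2\pi^2A$.

On the other hand, the choice $g=0$ in~\eqref{e_D} gives $D(\rho)\le\nu_\rho(c_b)\le1+A$. Consider the profile $\rho(u)=m+\frac12m(1-m)\sin(2\pi u_1)$. The set $\{|\rho-m|<2/A\}$ has measure at most $C/A$, with $C$ depending only on $m$, and $D(\rho)\le2$ outside this set. So $\cI(\rho)$ is bounded independently of $A$, while $\cS(\rho)>0$ does not depend on $A$. Thus $\alpha_*$ stays bounded and $\alpha_*/\gamma_*\to0$ as $A\to\infty$.\qed

\end{document}
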